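\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
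\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fP}{\mathfrak P}
\newcommand{\bz}{\mathbf z}

\begin{document}
\title[Artin vanishing for stacks of shtukas]{Artin vanishing for stacks of shtukas and Igusa varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a global function field. We prove that the partially compactly supported cohomology of every Igusa variety of $G$-shtukas vanishes above its dimension, at any level and with any torsion coefficients of order prime to the characteristic. Dually, the boundary of the corresponding Kottwitz--Rapoport stratum satisfies the Lefschetz hyperplane theorem. For Shimura varieties, the analogous bound is the source of the semi-perversity theorem of Caraiani and Scholze, and its proof uses minimal compactifications. Stacks of shtukas fail to be proper because the diagonal of $\Bun_G$ does; this is the failure measured by the bilinear form of Drinfeld and Wang. We deal with it without describing the boundary, by showing that a high Frobenius twist of a degenerating shtuka has almost good reduction.
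\end{abstract}
\maketitle

\section{Introduction}

\subsection{Some notation}
\subsubsection{}
Let $X$ be a smooth projective geometrically connected curve over a field $\bF_q$ of characteristic $p$. Stacks and their cohomology are taken over $k:=\overline{\bF}_q$. Let $G$ be a split connected reductive group and $B$ a Borel subgroup. Fix a nonempty finite set $S$ of closed points of $X$ and a finite subscheme $N\subset X-S$.

For a $k$-algebra $R$, we abbreviate $R\,\widehat\otimes_{\bF_q}\prod_{v\in S}F_v$ to $R(\!(t)\!)$, where $F_v$ is the local field at $v$. The $q$-Frobenius $\sigma$ of $R$ acts on this ring. Put $LG(R):=G(R(\!(t)\!))$. Let $I\subset LG$ be the Iwahori subgroup defined by $B$, and let $\bS$ be the set of simple reflections of the Iwahori--Weyl group of $LG$. To $s\in\bS$ corresponds a parahoric subgroup $P_s\supset I$.

\subsubsection{}
Let $Z$ be the stack of $G$-bundles on $X$ with a $B$-reduction over $S$. Adding a trivialization over $N$ gives a stack $Z_N$. For each $s$ there is a $\bP^1$-bundle $Z\to Z_s$, where $Z_s$ classifies bundles with $P_s$-structure. Put $\Hk_s:=Z\times_{Z_s}Z$. We use the same symbol in the presence of a level structure.

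\subsubsection{}
Fix an element $w$ of the Iwahori--Weyl group and a reduced expression $w=s_1\cdots s_d\tau$, where $\tau$ has length $0$. Choose a representative $\dot\tau\in LG(k)$ normalizing $I$, and set $\Phi(h):=\dot\tau\sigma(h)\dot\tau^{-1}$ for $h\in LG$. We also write $\Phi$ for the induced permutation of $\bS$, and for the corresponding endomorphism of $Z$ or $Z_N$ (Frobenius followed by a modification of length $0$). Define $s_r$ for all $r\ge1$ by $s_{r+d}=\Phi(s_r)$. The element $w$ is \emph{straight} if all the words $s_1\cdots s_r$ are reduced.

\subsection{Subject of this article}
\subsubsection{The stack $Y$}
Let $Y$ classify chains $z_0,\dots,z_d$ in $Z_N$ with $(z_{r-1},z_r)\in\Hk_{s_r}$, together with an isomorphism $\iota:z_d\to\Phi(z_0)$. Let $j:Y^\circ\hookrightarrow Y$ be the open substack on which no step lies in the diagonal of $\Hk_{s_r}$. Then $Y^\circ$ is the Kottwitz--Rapoport stratum of shtukas of relative position $w$ at $S$, and $Y$ is the Bott--Samelson resolution of its closure. The stack $Y$ is Deligne--Mumford and smooth of dimension $d$.

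\subsubsection{Sheaves of local origin}\label{sss:local}
A \emph{frame} of $z\in Z(R)$ is a trivialization of the $I$-torsor that $z$ defines on the formal neighborhood of $S$. Given frames of $z_0,\dots,z_d$, the steps of the chain have matrices $g_r\in P_{s_r}(R)$, and $\iota$ has a matrix $\gamma\in I(R)$. We call
\[
b=(g_1,\dots,g_d,\gamma)\in\fP(R),\qquad \fP:=P_{s_1}\times\dots\times P_{s_d}\times I,
\]
the \emph{local datum}. A change of frames $\kappa\in I^{d+1}$ acts by
\begin{equation}\label{e:gauge}
g_r\mapsto\kappa_rg_r\kappa_{r-1}^{-1},\qquad\gamma\mapsto\Phi(\kappa_0)\gamma\kappa_d^{-1}.
\end{equation}
So $Y^\circ$ maps to $\fP^\circ/I^{d+1}$, where $\fP^\circ$ is defined by $g_r\notin I$ for all $r$. A sheaf on $Y^\circ$ is \emph{of local origin} if it is the pullback of a locally constant sheaf on $\fP^\circ/I^{d+1}$ whose stalks are finite abelian groups of order prime to $p$. Such a sheaf may be wildly ramified along $Y-Y^\circ$.

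\begin{thm}\label{t:main}
Suppose that $w$ is straight. Then for every sheaf $\cE$ of local origin,
\[
H^i(Y,j_!\cE)=0\ \text{ for } i<d,\qquad H^i_c(Y,Rj_*\cE)=0\ \text{ for } i>d.
\]
The same holds for arbitrary $w$ if $q$ exceeds a constant depending only on $G$ and $d$.
\end{thm}

For straight $w$ there is no condition on $q$, $p$, $X$, $S$ or $N$, and the stack $Y$ is not truncated.

\subsubsection{Igusa varieties}
Every $\sigma$-conjugacy class in $LG(k)$ contains a straight $w$, and then $d=\langle2\rho,\nu\rangle$, where $\nu$ is the Newton point \cite{He}. For such $w$, the perfection of $\fP^\circ/I^{d+1}$ is the classifying stack of an Iwahori subgroup of the $\sigma$-centralizer \cite{Zh}. Its open subgroups give finite \'etale covers $\pi:\Ig\to Y^\circ$. These are the Igusa varieties of finite level, cf.\ \cite{Ne,HK}. We recall this only to explain the terminology; the proofs do not use it.

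Let $\Lambda=\mathbb Z/n$ with $p\nmid n$. By analogy with \cite{CS2,YZ}, we define
\[
R\Gamma_{c-\partial}(\Ig,\Lambda):=R\Gamma_c(Y,Rj_*\pi_*\Lambda).
\]
Thus supports are compact towards the cusps and unrestricted towards the smaller strata. The sheaf $\pi_*\Lambda$ is of local origin, so we get the following.

\begin{cor}\label{c:Igusa}
One has $H^i_{c-\partial}(\Ig,\Lambda)=0$ for $i>\dim\Ig$.
\end{cor}

Let $Y_{\le w}$ be the closure of $Y^\circ$ in the stack of all shtukas with Iwahori structure, and let $Y_{<w}:=Y_{\le w}-Y^\circ$. The map $Y\to Y_{\le w}$ is proper and is an isomorphism over $Y^\circ$. So the case $\cE=\Lambda$ of the theorem reads as follows.

\begin{cor}\label{c:Lef}
Under either hypothesis of Theorem~\ref{t:main}, the restriction map $H^i(Y_{\le w},\Lambda)\to H^i(Y_{<w},\Lambda)$ is bijective for $i<d-1$ and injective for $i=d-1$.
\end{cor}

\subsection{Motivation}
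\subsubsection{The diagonal of $\Bun_G$}
For $G=SL(2)$, Drinfeld and Wang \cite{DW} compare two bilinear forms on compactly supported automorphic functions. Their unramified kernels are the trace functions of $\Delta_!\overline{\mathbb Q}_\ell$ and $\Delta_*\overline{\mathbb Q}_\ell$, where $\Delta$ is the diagonal of $\Bun_G$. The kernels differ because $\Delta$ is not proper: an isomorphism of bundles can degenerate to a map of rank one. Wang \cite{Wa} extended the form to all split groups over function fields, and Chen \cite{Ch} proved the conjecture in Appendix~C of \cite{DW}.

Automorphic functions are the case $d=0$ of the cohomology of $Y$. For general $d$, the map from $Y$ to the stack of chains is a base change of the diagonal of $Z_N$. The same degenerations therefore make $Y$ non-proper. One wants to know which cohomological properties of projective varieties survive them. Theorem~\ref{t:main} says that the weak Lefschetz theorem does.

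\begin{ex}
Take $G=SL(2)$ and $N=\emptyset$. Let $S$ consist of two rational points $v_1,v_2$, and let $w$ be translation by the simple coroot at both. Then $w$ is straight and $d=4$. By Lang's theorem there are line bundles $\mathcal L$ of every degree with $\sigma^*\mathcal L\simeq\mathcal L(v_1-v_2)$. With suitable flags, the bundles $\mathcal L\oplus\mathcal L^{-1}$ give points of $Y^\circ$. So $Y^\circ$ is not quasi-compact, and Artin's theorem cannot be applied to it.
\end{ex}

\subsubsection{Relation with Shimura varieties}
The bound of Corollary~\ref{c:Igusa} is the geometric input in the torsion vanishing theorems of Caraiani and Scholze \cite{CS1,CS2}. Yang and Zhu \cite{YZ} proved it for Shimura varieties of Hodge type, in the form that the Igusa sheaf is connective for the exotic $t$-structure. In the non-compact case these proofs use two facts. The strata are well positioned at the boundary (see \cite{LS}), and their partial minimal compactifications are affine (see \cite{GK,CS2}).

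For shtukas, Igusa varieties are studied in \cite{Ne,HK,LH}, and compactifications in \cite{Dr,La,ND,Cp}. We have not found the above bound in the literature for non-proper stacks of shtukas. Our proof uses none of these compactifications.

\begin{rem}
We treat only split groups and torsion coefficients. We do not construct a minimal compactification, and we make no claim about $H^i_c(Y,Rj_*\cE)$ for $i<d$.
\end{rem}

\subsection{Structure of the article}
\subsubsection{}
Section~\ref{s:recoll} recalls line bundles and level structures. In Section~\ref{s:tube} we construct a Hasse section and compactify a truncation of $Y$. Artin's theorem then shows that a class of degree $<d$ is detected on the tube around the zero divisor of this section. The tube contains shtukas with bad reduction, and these are the whole difficulty.

In Section~\ref{s:models} we show that a high Frobenius twist of a point of the tube has an integral model with two properties. Its denominators are bounded independently of the twist, and its Hasse invariant is extremely small. Section~\ref{s:ST} proves a Serre--Tate theorem that allows denominators, and Section~\ref{s:contr} proves a contraction lemma for constructible sheaves. In Section~\ref{s:proof} these are used to deform the twisted tube into $Y-Y^\circ$ inside the untruncated stack.

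\subsubsection{Sources of the method}
The Hasse section imitates \cite[\S9]{DL}. Changing the model of a degenerating shtuka by means of its own Frobenius structure goes back to \cite{Dr,La}. The Serre--Tate theorem for shtukas without denominators is in \cite{AH}. The use of Frobenius as a contraction near a boundary is the idea of Fujiwara's theorem \cite{Fu}, and the dilatations of Section~\ref{s:contr} are those of ramification theory \cite{AS}.

\section{Recollections on shtukas and line bundles}\label{s:recoll}
We assume from now on that $d\ge1$ and $Y\ne\emptyset$. Fix a faithful representation $G\subset SL(V)$ over $\bF_q$. Then $G$ is closed in $\End V$. Write $V(z)$ for the vector bundle associated to $z$.

\subsection{The infinite chain}
\subsubsection{}
The stack of chains is smooth of relative dimension $d$ over $Z_N$ via $z_d$, and $\Phi$ has zero differential. As usual (see \cite{Va}), it follows that $Y$ is smooth of dimension $d$. For the same reason, the loci $D_r$ where the $r$-th step is trivial form a divisor with normal crossings.

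\subsubsection{}\label{sss:period}
There is an integer $n_0$ such that $\Phi^{n_0}$ fixes $\bS$ and is isomorphic to the geometric Frobenius $\Fr^{n_0}$ on $Z_N$ and on the stacks $\Hk_s$. Indeed, $\Phi^n$ differs from $\Fr^n$ by the modification attached to $\tau\sigma(\tau)\cdots\sigma^{n-1}(\tau)$. For sufficiently divisible $n$ this is a twist by a torsor under the connected center, trivialized over $N$. The torsor has degree $0$ because $Y\ne\emptyset$, so its class has finite order.

A point $y$ of $Y$ gives an infinite chain with $z_{r+d}=\Phi(z_r)$. If $n_0\mid n$, then $(z_{nd},\dots,z_{nd+d})$ is again a point of $Y$, namely $\Fr^n(y)$.

\subsection{Line bundles}
\subsubsection{The sections $f_s$}\label{sss:f}
Let $\cT_s$ be the relative tangent bundle of $Z\to Z_s$. Its degree on the fibers of $Z\to Z_{s'}$ is the affine Cartan integer $\langle\alpha_s,\alpha_{s'}^\vee\rangle$. On $\Hk_s$, the bundle $\pr_1^*\cT_s\otimes\pr_2^*\cT_s$ has a canonical section $f_s$ whose divisor is twice the diagonal. In frames, $f_s$ is a regular function on $P_s$ that vanishes exactly on $I$. Under left and right translation by $I$ it is multiplied by characters.

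Let $M$ be a line bundle on $Z$ of degree $m$ on the fibers of $Z\to Z_s$, and put $s(M):=M\otimes\cT_s^{-m}$. Since $M^2\otimes\cT_s^{-m}$ descends to $Z_s$, we have
\begin{equation}\label{e:reflect}
\pr_2^*M^2\otimes\pr_1^*s(M)^{-2}\simeq(\pr_1^*\cT_s\otimes\pr_2^*\cT_s)^m .
\end{equation}

\subsubsection{The bundle $L$}\label{sss:L}
Fix a closed point $x_0\notin S$, a $B$-stable complete flag in $V$, and a large integer $a$. Let $\cV_\nu(z)\subset V(z)(ax_0)$ consist of the sections whose restriction to $S$ lies in the $\nu$-th step of the flag. Put
\[
L:=\bigotimes_\nu\det R\Gamma(X,\cV_\nu)^{-1}.
\]
The common stabilizer in $LG(k)$ of the corresponding lattices is $I(k)$. Hence the degree $\lambda_s$ of $L$ on the fibers of $Z\to Z_s$ is positive. It depends only on $G$, $V$ and the type of $s$.

Let $\cF(z):=V(z)(ax_0)|_N$, viewed as a vector bundle on $Z$. The maps $R\Gamma(\cV_\nu)\to\cF$ give a morphism of vector bundles on the whole of $Z$,
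\begin{equation}\label{e:Pl}
\bigotimes_\nu\wedge^{\chi(\cV_\nu)}\cF^\vee\to L .
\end{equation}
Locally, write $R\Gamma(\cV_\nu)=[K^0\to K^1]$; a collection of $\chi(\cV_\nu)$ linear forms on $\cF$ is sent to the determinant of $K^0\to K^1\oplus\cO^{\chi(\cV_\nu)}$. On $Z_N$ the bundle $\cF$ is constant. So \eqref{e:Pl} gives a finite set of sections of $L$ over $Z_N$, defined over $\bF_q$. We call them the \emph{Pl\"ucker sections}.

\subsection{Level structures}
Let $U\subset Z$ be a quasi-compact open substack defined over $\bF_q$. Let $U_N\subset Z_N$ be its preimage, and let $Y_U\subset Y$ be defined by $z_0\in U$.

\begin{lem}\label{l:level}
For suitable $a$ and $m$, the following hold whenever $N\supset mx_0$.

(i) $U_N$ is a separated algebraic space. The Pl\"ucker sections define a morphism from $U_N$ to a projective space that is injective on $k$-points. In particular, $U_N$ is a quasi-projective scheme.

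(ii) The morphism $z_0:Y_U\to U_N$ is representable and proper. It is injective on the $k$-points of $Y_U^\circ$.
\end{lem}

\begin{proof}
We repeatedly use the following fact: in a bounded family of vector bundles on $X$, a section that vanishes on $mx_0$ is zero if $m$ is large. We prove (i) for a quasi-compact open $U'$ containing $\Phi(U)$ and all members of the chains of length $d$ that start in $U$. Choose $a$ so that the $\cV_\nu$ are globally generated and have no $H^1$ on $U'$.

For $z,z'\in U'_N(R)$, the complex $R\Gamma(\mathcal Hom(V(z),V(z'))(-N))$ is a vector bundle placed in degree $1$. So the maps $V(z)\to V(z')$ compatible with the level structures are represented by a closed subscheme of $\Spec R$. Compatibility with the $G$- and $B$-structures is a closed condition. Thus the diagonal of $U'_N$ is a closed immersion.

On $U'_N$, the spaces $H_\nu=H^0(\cV_\nu)$ are subbundles of the constant bundle $\cF$, and the Pl\"ucker sections are products of their Pl\"ucker coordinates. Suppose that $z$ and $z'$ give the same subspaces. The kernel of $H_\nu\otimes\cO_X\to\cV_\nu(z)$ maps to $\cV_\nu(z')$ by a map that vanishes on $N$, hence by zero. By symmetry we get isomorphisms $\cV_\nu(z)\simeq\cV_\nu(z')$ compatible with the level structures. They agree generically and satisfy the equations of $G$, because they do so on $N$. Hence $z\simeq z'$. Quasi-projectivity follows from Zariski's main theorem.

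The space of chains is proper over $U_N$, and $Y_U$ is closed in it because $U'_N$ is separated. A point of $Y^\circ_U$ is determined by the modification $z_0\dashrightarrow\Phi(z_0)$, since the word $s_1\cdots s_d$ is reduced. This modification has bounded poles and is prescribed on $N$, so it is determined by $z_0$.
\end{proof}

The rest of the article proves the next statement.

\begin{prop}\label{p:trunc}
In the situation of Theorem~\ref{t:main} and Lemma~\ref{l:level}, the restriction map $H^i(Y,j_!\cE)\to H^i(Y_U,j_!\cE)$ is zero for $i<d$.
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{t:main}]
Suppose first that $x_0\in N$. Replacing $N$ by $N+mx_0$ replaces $Y$ by a Galois cover whose group is a $p$-group, so pullback is injective on cohomology. Hence the restriction map of the proposition vanishes for every $U$. The groups $H^i(Y_U,j_!\cE)$ are finite, so $H^i(Y,j_!\cE)$ is their inverse limit. It therefore vanishes for $i<d$. The case $x_0\notin N$ follows from the Hochschild--Serre spectral sequence. Finally, $H^i_c(Y,Rj_*\cE)$ is dual to $H^{2d-i}(Y,j_!\cE^\vee)$ up to a Tate twist, and $\cE^\vee$ is of local origin.
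\end{proof}

From now on $U$, $a$ and $N$ are fixed as in Lemma~\ref{l:level}.

\section{The Hasse section and its tube}\label{s:tube}
In this section and the next, $n$ is a large multiple of $n_0$. The letter $C$ denotes positive constants independent of $n$.

\subsection{The Hasse section}
\subsubsection{}
Define line bundles $M_r$ and integers $m_r$ by descending induction:
\[
M_{nd}=L,\qquad m_r=\deg_{s_r}M_r,\qquad M_{r-1}=s_r(M_r).
\]
Here $\deg_s$ is the degree on the fibers of $Z\to Z_s$. Let $\lambda$ be the linear form on affine coroots with $\lambda(\alpha_s^\vee)=\lambda_s$. Then
\[
m_r=\lambda(s_{nd}\cdots s_{r+1}\alpha^\vee_{s_r}).
\]
So $m_r\ge1$ whenever the word $s_r\cdots s_{nd}$ is reduced. The translation part of an element of an affine Weyl group is bounded linearly by its length. Hence
\begin{equation}\label{e:m}
|m_r|\le C_G\,(nd-r+1),\qquad\sum_r|m_r|\le Cn^2,
\end{equation}
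where $C_G$ depends only on $G$ and $V$. We have $M_0=L\otimes\bigotimes_s\cT_s^{-e_s}$, where $e_s:=\sum_{s_r=s}m_r$.

\subsubsection{}
Let $f_r$ be the value of $f_{s_r}$ on the $r$-th step of the infinite chain. Put $\Ha:=\prod_{r=1}^{nd}f_r^{m_r}$. By \eqref{e:reflect} and \ref{sss:period}, this is a rational section on $Y$ of
\begin{equation}\label{e:bundle}
z_{nd}^*L^2\otimes z_0^*M_0^{-2}=z_0^*\Bigl(L^{2(q^n-1)}\otimes\bigotimes_s\cT_s^{2e_s}\Bigr).
\end{equation}

\begin{lem}\label{l:Ha}
Under either hypothesis of Theorem~\ref{t:main}, $\Ha$ is regular and its zero set is $Y-Y^\circ$.
\end{lem}

\begin{proof}
The multiplicity of $D_r$ in the divisor of $\Ha$ is $2\sum_{\nu=0}^{n-1}q^\nu m_{\nu d+r}$. If $w$ is straight, every term is positive. In general, the term with $\nu=n-1$ is at least $q^{n-1}$, because $s_1\cdots s_d$ is reduced. By \eqref{e:m}, it dominates the other terms once $q$ is large in terms of $C_G$ and $d$.
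\end{proof}

\subsection{A compactification}\label{ss:compact}
\subsubsection{}
By Lemma~\ref{l:level}, $U_N$ is a dense open subscheme of a scheme that is finite over the Pl\"ucker projective space. After blowing up the boundary, we get a projective scheme $\overline U\supset U_N$ with the following properties.
\begin{itemize}
\item The complement of $U_N$ is the support of an effective Cartier divisor $\partial$.
\item $L$ extends to a line bundle $\overline L$ generated by the Pl\"ucker sections, and each $\cT_s$ extends to a line bundle $\overline{\cT}_s$.
\item $\overline L^{a_0}(-\partial)$ is ample for some integer $a_0\ge1$.
\end{itemize}
Choose a reduced scheme $\overline Y_0$, proper over $\overline U$, that contains $Y_U$ as a dense open subscheme. Since $Y_U$ is proper over $U_N$, it is the preimage of $U_N$. None of these choices depends on $n$.

\subsubsection{}
Put $a_n:=\lfloor q^n/a_0\rfloor$ and
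\[
\overline M:=\overline L^{2(q^n-1)}(-a_n\partial)\otimes\bigotimes_s\overline{\cT}_s^{2e_s}.
\]
This bundle extends \eqref{e:bundle}. It is very ample on $\overline U$ for large $n$, since $a_n$ grows exponentially while $\sum|e_s|\le Cn^2$.

The section $\Ha$, together with a basis of $H^0(\overline U,\overline M)$, defines a morphism $\psi$ from $Y_U$ to a projective space $\bP$. Let $\overline Y\subset\overline Y_0\times\bP$ be the closure of its graph. Let $W\subset\overline Y$ be the open set where the coordinates other than $\Ha$ do not all vanish. On $W$, the section $\Ha$ extends to a regular section of $\overline M$. Its zero locus is the whole preimage in $\overline Y$ of the hyperplane $\{\Ha=0\}$.

\subsection{Cohomology of tubes}
\subsubsection{}\label{sss:T}
A \emph{chart} is a $k$-scheme $T$ of finite type with two effective Cartier divisors. We denote their local equations by $\theta$ and $\eta$, and put $\varpi:=\theta\eta$. Let $\jmath:T[1/\theta]\to T$ be the inclusion. For a bounded constructible torsion complex $\cG$ on $T[1/\theta]$, of order prime to $p$ and vanishing where $\eta=0$, put
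\[
\bT(T,\cG):=R\Gamma\bigl(\{\eta=0\},\,R\jmath_*\cG|_{\{\eta=0\}}\bigr).
\]
The definition makes sense for any $T$-scheme of finite type. Its value does not change if that scheme is replaced by the closure of the locus $\varpi\ne0$. We always make this replacement in fiber products. We need two standard properties.

(T1) By proper base change and cohomological descent, $\bT$ is compatible with proper pushforward and satisfies descent for $h$-covers.

(T2) Suppose that $T=\Spec A$ and $\theta,\eta\in A$. Then $\bT(T,\cG)=R\Gamma(\Spec\widehat A[1/\theta],\cG)$, where $\widehat A$ is the $\eta$-adic completion. Indeed, $A\to\widehat A$ is regular, so $R\jmath_*$ commutes with this base change by Popescu's theorem and smooth base change. It remains to apply Gabber's theorem \cite{Ga} that a torsion complex on a henselian pair has the same cohomology as its restriction to the closed subscheme.

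We regard $W$ as a chart, with $\theta$ an equation of $\partial$ and $\eta$ a local expression for $\Ha$. Thus $W[1/\theta]=Y_U$ and $W[1/\varpi]=Y_U^\circ$.

\begin{prop}\label{p:Artin}
Let $\cE'$ be any locally constant constructible torsion sheaf on $Y_U^\circ$ of order prime to $p$. Then $H^i(Y_U,j_!\cE')\to H^i\bT(W,j_!\cE')$ is injective for $i<d$.
\end{prop}

\begin{proof}
Let $\bA\subset\bP$ be the complement of $\{\Ha=0\}$. By Lemmas~\ref{l:level} and~\ref{l:Ha}, $\psi$ restricts to a quasi-finite map $\psi^\circ:Y_U^\circ=\psi^{-1}(\bA)\to\bA$. Apply the excision triangle to $R\psi_*j_!\cE'$. By proper base change it reads
\[
R\Gamma_c(\bA,R\psi^\circ_*\cE')\to R\Gamma(Y_U,j_!\cE')\to\bT(W,j_!\cE').
\]
The complex $\cE'[d]$ is perverse. Both $R\psi^\circ_*$ and $R\Gamma_c(\bA,-)$ are left $t$-exact \cite[4.2.4, 4.1.2]{BBD}. So the first term lies in degrees $\ge d$.
\end{proof}

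\section{Almost good reduction}\label{s:models}

\subsection{Models}
\subsubsection{Definitions}
Let $\theta$ be a nonzerodivisor of a $k$-algebra $R$, and put $R^\circ:=R[1/\theta]$. An element $g\in LG(R^\circ)$ is \emph{$c$-bounded} if the matrices $\theta^cg^{\pm1}\in\End V\otimes R^\circ(\!(t)\!)$ have entries in $R(\!(t)\!)$. Let $\bz,\bz'\in Z(R)$. An isomorphism between them over $(X-S)_{R^\circ}$ is \emph{$c$-bounded} if the induced map $V(\bz)\to V(\bz')$ and its inverse extend over $(X-S)_R$ after multiplication by $\theta^c$. Its matrix in any frames is then $c$-bounded.

A \emph{model} of $y\in Y(R^\circ)$ is a chain $\bz_0,\dots,\bz_d$ in $Z(R)$ extending the chain of $y$. Neither $\iota$ nor the level structure is required to extend. A model is \emph{$c$-bounded} if $\iota$ is. The local datum of a framed model has $g_r\in P_{s_r}(R)$ and $\gamma\in I(R^\circ)$. Write $f(b):=\prod_{r=1}^df_{s_r}(g_r)$.

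\begin{prop}\label{p:models}
There is an integer $c\ge1$ with the following property. For every $m$ there exist multiples $n,n'$ of $n_0$, an affine chart $T_0=\Spec A_0$ that is an $h$-cover of $W$, and a framed model over $A_0$ of the shtuka
\[
T_0[1/\theta]\to Y_U\xrightarrow{\Fr^{n'}}Y,
\]
such that:

(i) the model is $c$-bounded;

(ii) its two pullbacks to $T_0\times_WT_0$ are related by $c$-bounded isomorphisms;

(iii) its local datum $b$ satisfies $f(b)\in\varpi^mA_0$.
\end{prop}

The point is that $c$ does not depend on $m$. The proof occupies the rest of this section.

\subsection{Construction of the models}
\begin{lem}\label{l:extend}
There is an affine $h$-cover $T\to\overline Y_0$ such that $z_0\in Z(T[1/\theta])$ extends to some $\bz_0\in Z(T)$.
\end{lem}

\begin{proof}
Let $\cO$ be a valuation ring with algebraically closed fraction field, mapping to $\overline Y_0$, with $\theta\ne0$ in $\cO$. The ring $\cO[1/\theta]$ is strictly henselian, so the $G$-bundle $z_0$ over it has a $B$-reduction \cite[Theorem~1]{DS}. It is therefore trivial outside a relative effective divisor. So $z_0$ comes from a point of a Beilinson--Drinfeld Grassmannian, together with flags at $S$. The space of such data is ind-projective, so $z_0$ extends over $\cO$.

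The extension is defined over a subalgebra of finite type. By quasi-compactness of the Riemann--Zariski spaces of the components of $\overline Y_0$, finitely many such subalgebras give an $h$-cover.
\end{proof}

\subsubsection{The constant $c$}\label{sss:c}
Fix $T$ and $\bz_0$, with $\theta$ a global function on $T$. Since all schemes involved are noetherian, we can choose $c$ so that the following hold.
\begin{itemize}
\item[(a)] The isomorphism $\bz_0\simeq\sigma^*\bz_0$ over $(X-S)\times T[1/\theta]$ given by the shtuka is $c$-bounded.
\item[(b)] The isomorphism between the two pullbacks of $\bz_0$ to $T\times_{\overline Y_0}T$ is $c$-bounded.
\item[(c)] The level structure gives a basis of the source of \eqref{e:Pl} over $T[1/\theta]$. Multiplied by $\theta^c$, this basis is regular for $\bz_0$.
\item[(d)] For each of $L$ and $\cT_s$, the extensions to $T$ coming from $\overline U$ and from $\bz_0$ differ by at most $\theta^{\pm c}$.
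\end{itemize}

\subsubsection{Transport along the chain}\label{sss:transport}
The chains of a given length starting at $\bz_0$ form a tower of $\bP^1$-bundles over $T$. Take the closure of $T[1/\theta]$ in this tower. Over the resulting proper modification of $T$, any prescribed finite part of the infinite chain extends to a chain $\bz_0,\bz_1,\dots$ in $Z$.

All the $\bz_r$ are identified with $\bz_0$ over $X-S$, integrally. Under these identifications, each isomorphism $z_{r+d}\simeq\Phi(z_r)$ becomes the isomorphism in (a). This is because the chain from $z_d$ to $z_{r+d}$ is the image under $\Phi$ of the chain from $z_0$ to $z_r$. So all these isomorphisms are $c$-bounded.

In particular, $(\bz_{n'd},\dots,\bz_{n'd+d})$ is a model of $\Fr^{n'}(y)$ satisfying (i). By (b) it also satisfies (ii). For the same reason, (c) holds for every $\bz_r$ with the same $c$.

\subsection{The estimate}
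Let $\cO$ be a valuation ring mapping to $T\times_{\overline Y_0}W$, with $\varpi\ne0$ in $\cO$, and let $v$ be its valuation. Choose frames of the $\bz_r$ over $\cO$. Then $f_r\in\cO$. Put
\[
\delta_\nu:=v(f_{\nu d+1}\cdots f_{\nu d+d})\ge0 .
\]
The constants below do not depend on $\cO$.

\begin{lem}\label{l:est}
(i) $\sum_{r=1}^{nd}m_rv(f_r)\ge v(\eta)+(a_n-Cn^2)v(\theta)$.

(ii) $\delta_{\nu+1}\ge q\delta_\nu-C_1v(\theta)$, where $C_1$ does not depend on $n$ or $\nu$.
\end{lem}

\begin{proof}
(i) Choose a Pl\"ucker section $\xi$ generating $\overline L$ at the center of $v$, and local generators $\zeta_s$ of $\overline{\cT}_s$. Since $\xi$ is defined over $\bF_q$, we have $\xi(z_0)^{q^n}=\xi(z_{nd})$. By the definition of $\eta$, up to a unit,
\[
\Ha=\eta\,\theta^{a_n}\,\xi(z_{nd})^2\,\xi(z_0)^{-2}\prod_s\zeta_s^{2e_s}.
\]
Take valuations with respect to the lattices defined by $\bz_{nd}$ and $\bz_0$. The isomorphisms \eqref{e:reflect} are defined on $\Hk_s$, so the left side has valuation $\sum m_rv(f_r)$.

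The map \eqref{e:Pl} is regular on all of $Z$, whatever the closed fiber of $\bz_{nd}$ may be. So $v(\xi(z_{nd}))\ge-cv(\theta)$, by property (c) for $\bz_{nd}$. By (d), $v(\xi(z_0))$ and $v(\zeta_s)$ have absolute value at most $cv(\theta)$. Now use $\sum|e_s|\le Cn^2$.

(ii) Let $\gamma_r\in I(\cO[1/\theta])$ be the matrix of $z_{r+d}\simeq\Phi(z_r)$. It is $c$-bounded by \ref{sss:transport}, and $g_{r+d}=\gamma_r^{-1}\Phi(g_r)\gamma_{r-1}$. By \ref{sss:f}, $f_{r+d}$ equals $f_r^q$ times a unit and the values of certain characters of $I$ on $\gamma_r$ and $\gamma_{r-1}$. Only finitely many characters occur. Each is a polynomial in the matrix entries, so its valuation on $c$-bounded elements is bounded by a constant times $v(\theta)$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{p:models}]
By Lemma~\ref{l:est}(i) and \eqref{e:m}, there is $\nu<n$ with
\[
Cn^2\delta_\nu\ge v(\eta)+(a_n-Cn^2)v(\theta).
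\]
Fix $n$ so large that $a_n-Cn^2\ge(C_1+1)Cn^2$. Then $\delta_\nu-C_1v(\theta)\ge v(\varpi)/(Cn^2)$, where we take $C\ge1$. By Lemma~\ref{l:est}(ii), the quantity $\delta_\nu-C_1v(\theta)$ is multiplied by at least $q$ at each step. Hence
\[
\delta_{n'}\ge q^{n'-n}v(\varpi)/(Cn^2)\ge m\,v(\varpi)
\]
for all large $n'$, uniformly in $\cO$.

Let $T_0$ be a normal affine $h$-cover of $T\times_{\overline Y_0}W$ on which $\varpi$ is a nonzerodivisor. Choose it so that the chain extends as far as $\bz_{n'd+d}$, frames exist, and $\eta$ is a global function. The last inequality and normality give (iii).
\end{proof}

\section{A Serre--Tate theorem with denominators}\label{s:ST}

\subsection{Deformations of a local datum}
\subsubsection{}
Call a $k$-algebra $R$ with elements $\theta,\eta$ \emph{admissible} if it is noetherian and $\eta$-adically complete, and $\varpi=\theta\eta$ is a nonzerodivisor. Let $\widehat{R(\!(t)\!)}$ be the $\eta$-adic completion of $R(\!(t)\!)$. It consists of the two-sided series whose coefficients tend to $0$ in the negative direction.

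Let $K_e\subset G(\widehat{R(\!(t)\!)})$, $I_e\subset I(R)$ and $\fP_e\subset\fP(R)$ be the subgroups of elements congruent to $1$ modulo $\varpi^e$. The groups $I$ and $P_s$ are closed in $LG$, and $R\subset R^\circ$. So an $R^\circ$-point of one of them whose matrix entries are integral is an $R$-point.

Suppose that $g$ is $c$-bounded and $e\ge2c$. Then $h\mapsto g^{-1}\Phi(h)g$ maps $K_e$ to itself, and it is a contraction:
\begin{equation}\label{e:contr}
h\equiv h'\bmod\varpi^e\eta^m\ \Longrightarrow\ g^{-1}\Phi(h)g\equiv g^{-1}\Phi(h')g\bmod\varpi^e\eta^{m+1}.
\end{equation}
Indeed, $\Phi$ raises the modulus to the $q$-th power, while conjugation loses at most $\theta^{2c}$.

\subsubsection{}\label{sss:Def}
Fix $y\in Y(R^\circ)$ with a framed $c$-bounded model, and let $b$ be its local datum. For $e\ge2c$ and an admissible $R$-algebra $R'$, put
\[
\Def_e(R'):=b\,\fP_e/I_e^{d+1},
\]
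where the groups are formed over $R'$ and $I_e^{d+1}$ acts by \eqref{e:gauge}. This action preserves the coset $b\,\fP_e$, by \eqref{e:contr} applied to $\gamma$. There are natural maps $\Def_{e'}\to\Def_e$ for $e'\ge e$.

Suppose that a second framed $c$-bounded model of $y$ is related to the first by $c$-bounded isomorphisms, with matrices $\psi_r\in I(R^\circ)$. Acting by $(\psi_r)$ as in \eqref{e:gauge} gives a \emph{change of model} map from $\Def_{e+2c}$ for the first model to $\Def_e$ for the second. These maps are transitive.

Let $x_r:\bA^1\to P_{s_r}$ parametrize the root subgroup of $-\alpha_{s_r}$.

\begin{prop}\label{p:ST}
(i) The functor $\Def_e$ is represented by the $\eta$-adic completion of $R[u_1,\dots,u_d]$. The universal element is
\begin{equation}\label{e:univ}
\bigl(g_1x_1(\varpi^eu_1),\dots,g_dx_d(\varpi^eu_d),\gamma\bigr).
\end{equation}

(ii) To $b'\in\Def_e(R')$ one can attach functorially a shtuka $y'\in Y(R'^\circ)$ that has frames with local datum $b'$. For $b'=b$ one gets $y$.

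(iii) This construction is compatible with the maps $\Def_{e'}\to\Def_e$. It is compatible with change of model, through canonical and transitive isomorphisms.
\end{prop}

Note that $y'$ is not required to lie in any given truncation of $Y$.

\subsection{Proof of Proposition~\ref{p:ST}}
\subsubsection{Proof of (i)}
Let $b'=(g_1',\dots,g_d',\gamma')\in b\,\fP_e$. We show that a unique $\kappa\in I_e^{d+1}$ brings it to the form \eqref{e:univ}.

Start with any $\kappa_0\in I_e$. The condition on the last entry forces $\kappa_d=\gamma^{-1}\Phi(\kappa_0)\gamma'$, which lies in $I_e$. The set $x_r(\bA^1)\cdot I$ is an open neighborhood of $1$ in $P_{s_r}$. So, given $\kappa_r\in I_e$, there is a unique factorization
\[
g_r^{-1}\kappa_rg'_r=x_r(\varpi^eu_r)\,\kappa_{r-1},\qquad u_r\in R',\quad\kappa_{r-1}\in I_e.
\]
Going down from $r=d$ to $r=1$, we obtain a new value of $\kappa_0$. The first step is a contraction by \eqref{e:contr}, and the other steps preserve congruences. So there is a unique fixed point.

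\subsubsection{Proof of (ii)}
Put $g=\gamma g_d\cdots g_1$ and $g'=\gamma'g'_d\cdots g'_1$. Then $g$ is $c$-bounded and $g'^{-1}g\in K_e$. By \eqref{e:contr}, the equation $h_0=g'^{-1}\Phi(h_0)g$ has a unique solution $h_0\in K_e$. Put $h_r:=g'_rh_{r-1}g_r^{-1}\in K_e$. Then
\begin{equation}\label{e:h}
g'_r=h_rg_rh_{r-1}^{-1},\qquad\gamma'=\Phi(h_0)\gamma h_d^{-1},
\end{equation}
and $(h_r)$ is the only tuple in $K_e^{d+1}$ with this property.

Modulo $\eta^m$, the element $h_r$ is a point of $LG(R'/\eta^m)$. Use it to reglue $\bz_r$ along the formal neighborhood of $S$, by the Beauville--Laszlo theorem \cite{BL}. This gives compatible framed chains over the rings $R'/\eta^m$, with steps $g'_r$. By the Grothendieck existence theorem they come from a framed chain $\bz'_r$ over $R'$.

Next we define a map $V(\bz'_d)\to V(\Phi\bz'_0)$ modulo $\eta^m$. Take $\theta^c\iota$ over $X-S$ and $\theta^c\gamma'$ on the formal neighborhood of $S$. Both are integral, and they match by \eqref{e:h}. These maps also algebraize. Dividing by $\theta^c$, we get a map $\iota'$ over $X_{R'^\circ}$ whose expansion at $S$ is $\gamma'\in I(R'^\circ)$.

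A section of a vector bundle on $X_{R'}$ is determined by its expansion at $S$. So $\iota'$ satisfies the equations of $G$ in $\End V$, and it is an isomorphism $z'_d\to\Phi(z'_0)$. Over $N$, neither the bundles nor $\iota$ have changed. Hence the level structure of $y$ gives one for the new shtuka $y'$.

Acting on $b'$ by $\kappa\in I_e^{d+1}$ replaces $h_r$ by $\kappa_rh_r$. This changes only the frames.

\subsubsection{Proof of (iii)}
The first assertion follows from the uniqueness of $(h_r)$. By the same uniqueness, a change of model replaces $h_r$ by $\psi_rh_r\psi_r^{-1}$. Multiply the given isomorphism between the two models by $\theta^c$. Modulo $\eta^m$, its restriction to $X-S$ matches $\theta^c\psi_r$ in the new frames.

Algebraizing as before, we get an isomorphism between the two deformed shtukas over $R'^\circ$. It is characterized by having expansion $\psi_r$ at $S$, which gives transitivity. \qed

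\section{A contraction lemma}\label{s:contr}
This section does not involve shtukas.

\subsection{The statement}
\subsubsection{Balls}
Let $Q\subset\bA^r$ be a closed subscheme, with coordinates $x_l$. Let $\Spec A$ be a chart with $\theta,\eta\in A$, and let $b\in Q(A[1/\theta])$. Define $\Ball(b,\varpi)$ to be the spectrum of the $A$-subalgebra of $A[1/\varpi]\otimes\cO(Q)$ generated by the elements $(x_l-x_l(b))/\varpi$.

This is a chart over $\Spec A$. It has a section given by $b$, which we call its \emph{center}. After inverting $\theta$ it maps to $Q$, and we call this map the \emph{tautological point}.

\begin{prop}\label{p:contr}
Let $f\in\cO(Q)$ and $i\in\mathbb Z$. Let $\cK$ be a bounded constructible torsion complex on $Q$, of order prime to $p$, that vanishes where $f=0$. Then there is an integer $m$ with the following property. For all $A,\theta,\eta,b$ as above with $\theta x_l(b)\in A$ for all $l$ and $f(b)\in\varpi^mA$, restriction to the center
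\[
H^i\bT(\Ball(b,\varpi),\cK)\to H^i\bT(\Spec A,\cK)
\]
is zero.
\end{prop}

\subsection{Proof of Proposition~\ref{p:contr}}
\subsubsection{Extensions}
Let $\cK'\to\cK\to\cK''$ be a distinguished triangle, and suppose that the assertion holds for $\cK'$ and $\cK''$ in degree $i$. We show that it holds for $\cK$.

Let $b_1$ be the tautological point of $\Ball(b,\varpi^e)$. If $e$ and $m$ are large, then $f(b_1)$ is divisible by a large power of $\varpi$. Moreover, $\Ball(b_1,\varpi)$ maps to $\Ball(b,\varpi)$. So the assertion for $\cK''$, with $\Ball(b,\varpi^e)$ as the base, shows that a class on $\Ball(b,\varpi)$ comes from $\cK'$ after restriction to $\Ball(b,\varpi^e)$. The assertion for $\cK'$, with $\theta^e,\eta^e$ in place of $\theta,\eta$, shows that this class then vanishes at the center.

\subsubsection{Reduction to normal crossings}
Every constructible sheaf embeds in a finite sum of direct images of constant sheaves under finite maps \cite[IX, 2.14]{SGA4}. Combine this with de Jong's alterations \cite{dJ}. We see that a sheaf vanishing on $\{f=0\}$ embeds in the degree $0$ cohomology of a finite sum of complexes $R\pi_*j'_!\Lambda$ of the following kind.

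Here $\Lambda$ is a constant sheaf, and $\pi:Q'\to Q$ is proper. The scheme $Q'$ is the preimage of $\bA^r$ under a morphism $\overline Q'\to\bP^r$, with $\overline Q'$ smooth and projective. The map $j'$ is the inclusion of $\{f\ne0\}$ in $Q'$. The complement of $\{f\ne0\}$ in $\overline Q'$ is a divisor with strict normal crossings.

The cone of this embedding lies in degrees $\ge0$. We argue by induction on $i$, for all complexes in degrees $\ge0$. By the previous paragraph on extensions, it remains to treat $\cK=R\pi_*j'_!\Lambda$.

\subsubsection{A ball upstairs}
Let $T$ be the closure of $\Spec A[1/\varpi]\times_QQ'$ in $\Spec A\times\overline Q'$, and let $b':T\to\overline Q'$ be the projection. By (T1), $\bT(\Spec A,\cK)=\bT(T,j'_!\Lambda)$.

Let $J$ be the ideal of the graph of $b'$ in $T\times\overline Q'$, and let $T^+$ be the relative spectrum of $\cO[J/\varpi^3]$. It has a section $T\to T^+$ and a projection $b'':T^+\to\overline Q'$.

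Locally on $\overline Q'$, write $x_l=y_l/y_0$, where the $y_l$ ($0\le l\le r$) generate the unit ideal. Since $\theta x_l(b)\in A$, the function $y_0(b')$ divides $\theta$. We have $y_l(b'')\equiv y_l(b')$ modulo $\varpi^3$. So near $\{\eta=0\}$, the function $y_0(b'')$ is a unit multiple of $y_0(b')$, and
\[
x_l(b'')-x_l(b')\in\varpi^3\theta^{-2}\cO\subset\varpi\cO.
\]
Thus a neighborhood of $\{\eta=0\}$ in $T^+$ maps to $\Ball(b,\varpi)$. After inverting $\theta$, it maps to $\Ball(b,\varpi)\times_QQ'$. Hence restriction to the center factors through $\bT(T^+,j'_!\Lambda)$. We show that this complex is zero.

\subsubsection{Vanishing}
By (T1) we may work $h$-locally on $T$ near $\{\eta=0\}$. So we may assume that $b'$ lands in an open set with \'etale coordinates $z_l$ adapted to the normal crossings divisor. On it, $\pi^*f$ is a unit times a Laurent monomial in the $z_l$, with bounded exponents.

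If $z_l$ defines a component at infinity, then $z_l(b')$ divides $\theta$. Consider a valuation centered on $\{\eta=0\}$. If $m$ is large, the condition $f(b)\in\varpi^mA$ forces $v(z_l(b'))\ge3v(\varpi)$ for some $z_l$ defining a component of $\{f=0\}$ in $Q'$. After a blow-up and a further localization, we may assume that $z_1$ defines such a component and $z_1(b')\in\varpi^3\cO_T$.

The functions $u_l=(z_l(b'')-z_l(b'))/\varpi^3$ define a map from $T^+$ to an affine space over $T$. It is \'etale near $\{\eta=0\}$ and is an isomorphism over this locus. So we may replace $T^+$ by that affine space.

After translating $u_1$, we have $z_1(b'')=\varpi^3u_1$, and the other $z_l(b'')$ do not involve $u_1$. Our sheaf is therefore the external product of a sheaf in the remaining variables with the extension by zero from $\{u_1\ne0\}\subset\bA^1$. By smooth base change, $R\jmath_*$ preserves this form. The cohomology of such a product vanishes by homotopy invariance. \qed

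\section{Proof of Proposition~\ref{p:trunc}}\label{s:proof}

\subsection{The tower of deformations}
\subsubsection{}\label{sss:Q}
Put $\cG:=j_!\cE$. Since $\cE$ is of local origin, there are a finite-dimensional congruence quotient $Q$ of $\fP$ and a constructible sheaf $\cK$ on $Q$ with the following properties. The function $f$ descends to $Q$, and $\cK$ vanishes where $f=0$. For every framed shtuka, the pullback of $\cG$ is isomorphic to the pullback of $\cK$ by the local datum.

The kernel of $\fP\to Q$ is split pro-unipotent and $Q$ is affine. So this map has a section as a map of schemes. Fix one that sends $1$ to $1$, and fix a closed embedding of $Q$ in an affine space.

\subsubsection{}
Let $c$ be as in Proposition~\ref{p:models}. We will choose integers
\[
2c=e_0<e_1<\dots<e_d\quad\text{and}\quad m,
\]
depending only on $c$, $d$, $Q$ and $\cK$. Apply Proposition~\ref{p:models} with this $m$. Let $T_l=\Spec A_l$ be the \v Cech nerve of $T_0\to W$, with the convention of \ref{sss:T}. We use only the terms with $0\le l\le d$ and the face maps.

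Over $\widehat A_l$, the shtuka $\Fr^{n'}(y)$ has $l+1$ framed models, one for each vertex. They are $c$-bounded and are related by $c$-bounded isomorphisms. For $0\le\mu\le d$, let $R^\mu_l$ be the ring representing $\Def_{e_\mu+2cl}$ for the model at vertex $0$. Put $P_l^\mu:=\Spec R^\mu_l[1/\theta]$.

For fixed $\mu$, the $P^\mu_l$ form a semi-simplicial scheme. The face map that omits vertex $0$ is a change of model, and the other face maps are the natural ones. The identities between them hold by transitivity. Proposition~\ref{p:ST} gives compatible morphisms
\begin{equation}\label{e:tower}
\Spec\widehat A_\bullet[1/\theta]\to P^d_\bullet\to\dots\to P^1_\bullet\to P^0_\bullet\to Y.
\end{equation}
The first arrow is the trivial deformation. The composite is the natural map to $Y_U$ followed by $\Fr^{n'}$.

\begin{lem}\label{l:ghost}
If $e_{\mu+1}$ and $m$ are large enough in terms of $e_\mu$, $c$, $d$, $Q$ and $\cK$, then $H^i(P_l^\mu,\cG)\to H^i(P_l^{\mu+1},\cG)$ is zero for all $i\le d$ and $l\le d$.
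\end{lem}

\begin{proof}
Put $A:=A_l[u_1,\dots,u_d]$, so that $\widehat A=R_l^{\mu+1}$. Let $b_1\in\fP(A[1/\theta])$ be the universal element \eqref{e:univ}, and let $\bar b_1$ be its image in $Q$. The coordinates of $\bar b_1$ have denominators dividing a power of $\theta$ that depends only on $c$ and $Q$.

Let $\bar b_2$ be the tautological point of $\Ball(\bar b_1,\varpi^e)$. Choose $e$, in terms of $e_\mu$, $c$, $d$ and $Q$, so large that the following hold. The coordinates of $\bar b_1$ lie in $\theta^{-e}A$. The point $\bar b_1^{-1}\bar b_2$ of $Q$ is integral and congruent to $1$ modulo $\varpi^{e_\mu+2cd}$.

Lift $\bar b_1^{-1}\bar b_2$ to $\beta\in\fP$ by the section fixed in \ref{sss:Q}. Then $b_1\beta$ is an element of $\Def_{e_\mu+2cl}$ over the completion of the ball. This gives a map from that completion, with $\theta$ inverted, to $P_l^\mu$. Its restriction to the center is $P_l^{\mu+1}\to P_l^\mu$. By Proposition~\ref{p:ST}(ii), the pullback of $\cG$ under it is isomorphic to $\bar b_2^*\cK$.

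By Proposition~\ref{p:models}(iii), $f(b_1)$ is divisible by $\varpi^{\min(m,e_{\mu+1})}$. Now apply (T2) and Proposition~\ref{p:contr}, with $\theta^e,\eta^e$ in place of $\theta,\eta$.
\end{proof}

\subsection{End of the proof}
Choose $e_1,\dots,e_d$ successively, and then $m$, as in Lemma~\ref{l:ghost}. Let $\alpha\in H^i(Y,\cG)$ with $i<d$. Pull it back to the cohomology of the truncated semi-simplicial schemes $P^\mu_\bullet$.

These cohomology groups are filtered by simplicial degree. By Lemma~\ref{l:ghost}, the map $P_\bullet^{\mu+1}\to P^\mu_\bullet$ is zero on the first page of the associated spectral sequence in total degree $i$. So it moves a class of degree $i$ at least one step deeper in the filtration. The filtration on $H^i$ has at most $i+1\le d$ steps. Hence $\alpha$ vanishes on $P^d_\bullet$, and by \eqref{e:tower} it vanishes on $\Spec\widehat A_\bullet[1/\theta]$.

By (T1) and (T2), this truncated semi-simplicial scheme computes $\bT(W,\Fr^{n'*}\cG)$ in degrees $<d$. So $\Fr^{n'*}(\alpha|_{Y_U})$ has zero image in $H^i\bT(W,\Fr^{n'*}\cG)$. By Proposition~\ref{p:Artin}, applied to $\cE'=\Fr^{n'*}\cE$, we get $\Fr^{n'*}(\alpha|_{Y_U})=0$.

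The map $\Fr^{n'}:Y_U\to Y_U$ is a universal homeomorphism, so $\alpha|_{Y_U}=0$. This proves Proposition~\ref{p:trunc}, and with it Theorem~\ref{t:main}. \qed

\begin{thebibliography}{SGA4}
\bibitem[AS]{AS} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. 124 (2002).
\bibitem[AH]{AH} E.~Arasteh Rad and U.~Hartl, \emph{Local $\mathbb P$-shtukas and their relation to global $\mathfrak G$-shtukas}, M\"unster J. Math. 7 (2014).
\bibitem[BL]{BL} A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris 320 (1995).
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[CS1]{CS1} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, arXiv:1511.02418.
\bibitem[CS2]{CS2} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, arXiv:1909.01898.
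\bibitem[Ch]{Ch} L.~Chen, \emph{Deligne--Lusztig duality on the moduli stack of bundles}, preprint (2020).
\bibitem[Cp]{Cp} \emph{On compactifications of stacks of shtukas}, arXiv:2612.09544.
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[DL]{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Cohomology of compactified manifolds of modules of $F$-sheaves of rank 2}, J. Soviet Math. 46 (1989).
\bibitem[DS]{DS} V.~Drinfeld and C.~Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).
\bibitem[DW]{DW} V.~Drinfeld and J.~Wang, \emph{On a strange invariant bilinear form on the space of automorphic forms}, Selecta Math. 22 (2016).
\bibitem[Fu]{Fu} K.~Fujiwara, \emph{Rigid geometry, Lefschetz--Verdier trace formula and Deligne's conjecture}, Invent. Math. 127 (1997).
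\bibitem[Ga]{Ga} O.~Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. 87 (1994).
\bibitem[GK]{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem[HK]{HK} P.~Hamacher and W.~Kim, \emph{Point counting on Igusa varieties for function fields}, arXiv:2208.01069.
\bibitem[He]{He} X.~He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).
\bibitem[La]{La} L.~Lafforgue, \emph{Une compactification des champs classifiant les chtoucas de Drinfeld}, J. Amer. Math. Soc. 11 (1998).
\bibitem[LS]{LS} K.-W.~Lan and B.~Stroh, \emph{Compactifications of subschemes of integral models of Shimura varieties}, Forum Math. Sigma 6 (2018).
\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale}, arXiv:2602.04978.
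\bibitem[Ne]{Ne} S.~Neupert, \emph{Foliations and the cohomology of moduli spaces of bounded global $G$-shtukas}, arXiv:1610.05935.
\bibitem[ND]{ND} T.~Ngo Dac, \emph{Compactification des champs de chtoucas et th\'eorie g\'eom\'etrique des invariants}, Ast\'erisque 313 (2007).
\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305.
\bibitem[Va]{Va} Y.~Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. 10 (2004).
\bibitem[Wa]{Wa} J.~Wang, \emph{On an invariant bilinear form on the space of automorphic forms via asymptotics}, Duke Math. J. 167 (2018).
\bibitem[YZ]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.
\bibitem[Zh]{Zh} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, preprint (2025).
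\end{thebibliography}
\end{document}
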